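\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\db}{\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[$L^p$ and Lipschitz estimates for the $\db$-Neumann problem]
{Sharp $L^{p}$ and Lipschitz Estimates for the $\db$-Neumann Problem on
Lineally Convex Domains of Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a smoothly bounded lineally convex domain of finite type in
$\C^n$, and let $m_q$ be the maximal order of contact of its boundary with
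complex affine $q$-planes. We prove that, for $1\le q\le n-1$, the
$\db$-Neumann operator $N_q$ gains $2/m_q$ derivatives in the Sobolev spaces
$L^p_s$, $1<p<\infty$, $s\ge0$, and in the Lipschitz spaces, and that this gain
is optimal. The operators $\db^*N_q$ and $\db N_q$ gain $1/m_q$ derivatives.
We also prove that the Bergman projections on forms of every degree are bounded
on $L^p_s$. No condition is imposed on the eigenvalues or eigenvectors of the
Levi form.
\end{abstract}

\maketitle

\section{Introduction}

On a pseudoconvex domain of finite type the $\db$-Neumann operator is
regularizing in the $L^2$ Sobolev scale, and it is a long-standing problem to
decide when the same is true in $L^p$ and Lipschitz spaces.

We solve this problem for smoothly bounded lineally convex domains of finite
type in $\C^n$, and in particular for convex ones.

The first theorem gives the optimal $L^p$ Sobolev and Lipschitz estimates for
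the $\db$-Neumann operator $N_q$. Such estimates are classical on strictly
pseudoconvex domains (P.~Greiner \& E.~M.~Stein \cite{GS77}, see also
\cite{BGS87}) and on domains of finite type in $\C^2$ (\cite{FK88},
\cite{CNS92}). In higher dimension, estimates for $N_q$ or for its boundary
analogue were obtained when the Levi form is diagonalizable (\cite{FKM90}), when
its eigenvalues are comparable (\cite{Koe04}), and on decoupled boundaries
(\cite{NS06}). A convex domain need not have any of these properties. To our
knowledge the problem was open for $N_1$ on convex domains of finite type in
$\C^n$ for every $n\ge3$. Some hypothesis beyond finite type is necessary:
Y.-H.~Du \cite{Du26} has recently found real-analytic pseudoconvex domains in
$\C^3$ on which the $\db$-equation has no sup-norm estimate.

The second theorem concerns the Bergman projection $\Pi_q$ on $(0,q)$-forms. For
$q=0$ its regularity is due to J.~McNeal \& E.~M.~Stein \cite{MS94} in the convex
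case, and to P.~Charpentier \& Y.~Dupain \cite{CD14} for a class containing the
lineally convex domains. Integral formulas give solutions of the $\db$-equation
with sharp estimates in every degree: see \cite{DFF99}, \cite{Cum01},
\cite{Hef02}, \cite{Yao24} for convex domains and \cite{DFi06}, \cite{CDM14},
\cite{CD18}, \cite{CD23} for lineally convex ones. Together with $\Pi_0$ they
control $\db^*N_1$ on $\db$-closed forms. They control neither $N_q$ nor the
canonical solution in higher degree, because for that one needs $\Pi_q$ with
$q\ge1$.

\medskip

Our starting point is the way Charpentier and Dupain compare two weighted Bergman
projections in \cite[Section~4]{CD18}, following \cite{CDM15}. If $g$ is
$\db$-closed and $\varphi$ is a function, then $\varphi g$ is $\db$-closed up to
a solution of $\db u=\db\varphi\wedge g$, and a gain for this equation, coming
from the anisotropic geometry, starts a bootstrap. We use this in every degree,
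with multipliers $\varphi$ which almost vanish at a given point, namely large
powers of the modulus of the Diederich--Forn{\ae}ss support function. As in
\cite{CD18}, that function only has to be holomorphic locally. Combined with
the vector field method of H.~Boas \& E.~Straube \cite{BS91}, this gives $L^2$
estimates with fast decay between two extremal polydisks.

For holomorphic functions, the mean value property on polydisks would now finish
the proof. Forms have no such property. All the Euclidean scales between the
smallest and the largest radius of a polydisk contribute, as they do in the
decoupled model of A.~Nagel \& E.~M.~Stein \cite{NS06}. We treat these scales
with an anisotropic Caccioppoli inequality. No parametrix is constructed.

\section{Notations and main results}

We use the following notations.
\begin{itemize}
\item $\Omega\subset\C^n$, $n\ge2$, is a bounded domain with smooth boundary, of
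finite type $m$. It is lineally convex: near each boundary point, the complex
tangent hyperplanes do not meet $\Omega$. We fix a smooth defining function
$\rho$ as in \cite[Section~2]{CD18}, and $\delta$ is the distance to
$\partial\Omega$.
\item $m_q$ is the largest order of vanishing at $\zeta$ of the restriction of
$\rho$ to $\zeta+E$, for $\zeta\in\partial\Omega$ and $E$ a complex subspace of
dimension $q$. Thus $m\ge m_1\ge\dots\ge m_{n-1}\ge2$ and $m_n=1$.
\item $N_q$ is the $\db$-Neumann operator on $(0,q)$-forms for the Euclidean
metric, and $\Pi_q$ is the orthogonal projection of $L^2_{(0,q)}(\Omega)$ onto
$\ker\db$.
\item $L^p_s$ is the Sobolev (Bessel potential) space on $\Omega$. $\Lambda_s$ is
the Lipschitz space, taken in the sense of Zygmund when $s$ is an integer. For
forms these spaces are defined coefficientwise. For $p<2$, operators are
extended from smooth forms by continuity.
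\end{itemize}

The main result is the following.

\begin{thm}\label{thm:N}
Let $1\le q\le n-1$.
\begin{enumerate}
\item For $p\in\left]1,+\infty\right[$ and $s\ge0$, $N_q$ is continuous from
$L^p_s$ to $L^p_{s+2/m_q}$, and $\db^*N_q$ and $\db N_q$ are continuous from
$L^p_s$ to $L^p_{s+1/m_q}$.
\item For $s>0$, $N_q$ is continuous from $\Lambda_s$ to $\Lambda_{s+2/m_q}$, and
$\db^*N_q$ and $\db N_q$ are continuous from $\Lambda_s$ to $\Lambda_{s+1/m_q}$.
This remains true for $s=0$ with $L^\infty$ in place of $\Lambda_0$.
\end{enumerate}
\end{thm}

\begin{rem*}
\leavevmode
\begin{itemize}
\item The data are not assumed to be $\db$-closed. The case $q=n$ is the
Dirichlet problem.
\item On convex domains, $1/m_q$ is the gain obtained in \cite{Hef02} and
\cite{Yao24} for non canonical solution operators.
\item For $p=2$, (1) amounts to a subelliptic estimate of order $1/m_q$. We prove
it for completeness and do not regard it as new; see \cite{McN92}, \cite{CD14}
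and \cite{Sar26}.
\end{itemize}
\end{rem*}

\begin{thm}\label{thm:P}
For $0\le q\le n$, $p\in\left]1,+\infty\right[$ and $s\ge0$, the projection
$\Pi_q$ is continuous from $L^p_s$ to itself.
\end{thm}

Since $\db^*N_q\db u=u-\Pi_{q-1}u$, the canonical solution is, up to a constant,
as good as any other one:

\begin{cor*}
Let $1\le q\le n$, $p\in\left]1,+\infty\right[$ and $s\ge0$. If an $L^2$
$(0,q)$-form $f$ is equal to $\db u$ with $u\in L^2\cap L^p_s$, then
$\|\db^*N_qf\|_{L^p_s}\le C\|u\|_{L^p_s}$.
\end{cor*}

Finally, the gain of $N_q$ cannot be improved:

\begin{thm}\label{thm:sharp}
Let $1\le q\le n-1$. If $N_q$ is continuous from $L^p$ to $L^p_a$ for some
$p\in\left]1,+\infty\right[$, or from $L^\infty$ to $\Lambda_a$, then
$a\le2/m_q$.
\end{thm}

\section{Proofs of Theorems \ref{thm:N} and \ref{thm:P}}

In this section we fix $q\in\{1,\dots,n\}$ and $\kappa$ with
$0<\kappa\le\min\{1/2,1/m_q\}$. We write $K=K_q=\db^*N_q$, and $\Pi$ for the
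Bergman projection in any degree. Then
\begin{equation}\label{eq:hodge}
\db K=\Pi,\qquad \Pi K=0,\qquad \db K^*=0,\qquad \db^*K^*=\mathrm{Id}-\Pi .
\end{equation}
The pair $(S,\gamma)$ will stand for one of $(\Pi,0)$, $(K,\kappa)$,
$(K^*,\kappa)$. Let $L^\infty_k$ be the space of functions whose derivatives of
order at most $k$ are bounded. We shall prove:

\begin{prop}\label{prop:main}
Let $k\ge0$ be an integer. For $1<p<\infty$, $S$ is continuous from $L^p_k$ to
$L^p_{k+\gamma}$. Moreover $K$ and $K^*$ are continuous from $L^\infty_k$ to
$\Lambda_{k+\kappa}$.
\end{prop}

By complex interpolation the first assertion extends to $L^p_s$, $s\ge0$, which
gives Theorem~\ref{thm:P}. By real interpolation the second one shows that $K$
and $K^*$ map $\Lambda_s$ to $\Lambda_{s+\kappa}$ for $s>0$. We apply this in
degrees $q$ and $q+1$ with $\kappa=1/m_q$. Theorem~\ref{thm:N} then follows from
the identities
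\[
\db N_q=K_{q+1}^*,\qquad N_q=K_q^*K_q+K_{q+1}K_{q+1}^* .
\]

Below, $\|\cdot\|$ is the norm of $L^2(\Omega)$ or the $L^2$ operator norm, and
$\|\cdot\|_E$ is the norm of $L^2(E\cap\Omega)$. Vector fields act on forms
coefficientwise. We denote by $\iota_\nu$ the adjoint of
$d\bar z_\nu\wedge\cdot$, so that the formal adjoint of $\db$ is
$\vartheta=-\sum\iota_\nu\partial_{z_\nu}$. The space $\cD$ consists of the forms
which are smooth on $\overline\Omega$ and lie in the domain of $\db^*$, that is,
satisfy $\sum\rho_{z_\nu}\iota_\nu u=0$ on $\partial\Omega$. The complex Hessian
of a function $\psi$ in the direction $v$ is $\cL\psi(v)$.

\medskip

We first recall the geometry of $\Omega$. Let $\zeta$ be near $\partial\Omega$,
$\ep$ small and $v$ a unit vector. Then $\tau(\zeta,v,\ep)$ is the radius of the
largest disk $\{|\lambda|<\tau\}$ on which
$|\rho(\zeta+\lambda v)-\rho(\zeta)|<\ep$. In an extremal basis $(e_\nu)$, the
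vector $e_1$ is the unit normal, and each following $e_\nu$ minimizes
$\tau(\zeta,\cdot,\ep)$ among the unit vectors orthogonal to the preceding ones.
We put $\tau_\nu=\tau_\nu(\zeta,\ep)=\tau(\zeta,e_\nu,\ep)$ and
\[
\Big|\sum v_\nu e_\nu\Big|_{\zeta,\ep}^2=\sum|v_\nu|^2/\tau_\nu^2 .
\]
The extremal polydisk $P_\ep(\zeta)$ has center $\zeta$ and radii $c_0\tau_\nu$.
We only use the range $\delta(\zeta)\lesssim\ep\lesssim1$. If $\zeta$ is not near
the boundary, or $\ep$ is not small, then $\ep\simeq1$ and we put $\tau_\nu=\ep$.
Let
\[
d(z,\zeta)=\inf\big\{\ep\ge\delta(z)+\delta(\zeta):\
|z-\zeta|_{z,\ep}+|z-\zeta|_{\zeta,\ep}\le1\big\}.
\]
This symmetric function is equivalent to the usual pseudo-distance plus
$\delta(z)+\delta(\zeta)$, and it satisfies a quasi-triangle inequality. We use
the following facts, which come from \cite{Con02}, \cite{DF03}, \cite{DFi06},
\cite{CDM14} and are collected in \cite[Section~3]{CD18}.
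\begin{itemize}
\item[(G1)] $\ep\simeq\tau_1\lesssim\tau_2\le\dots\le\tau_n\lesssim\ep^{1/m}$,
and for $\lambda\ge1$
\[
\lambda^{-1}|v|_{\zeta,\ep}\lesssim|v|_{\zeta,\lambda\ep}\lesssim
\lambda^{-1/m}|v|_{\zeta,\ep}.
\]
\item[(G2)] If $|z-\zeta|_{\zeta,\ep}\lesssim1$, then
$|\cdot|_{z,\ep}\simeq|\cdot|_{\zeta,\ep}$.
\item[(G3)] $|D^k\rho(\zeta)(v_1,\dots,v_k)|\lesssim
\ep\,|v_1|_{\zeta,\ep}\cdots|v_k|_{\zeta,\ep}$ for $k\ge1$.
\item[(G4)] There is $R_0>0$ with the following property. For $\zeta\in\Omega$
near $\partial\Omega$ there is a holomorphic function $F_\zeta$ on
$B(\zeta,2R_0)$, bounded uniformly in $\zeta$, such that
$|F_\zeta(z)|\gtrsim d(z,\zeta)$ for $z\in\overline\Omega$, and
$|F_\zeta|\lesssim\ep$ on $P_\ep(\zeta)$ for small $\ep\ge\delta(\zeta)$.
\end{itemize}
The function $F_\zeta$ is $\rho(\zeta)$ plus a small multiple of the support
function of \cite{DF03}. It is the denominator of the kernels of \cite{CD18}; see
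Lemmas~3.5 and~3.6 there.

Let $E$ be spanned by $e_{n-q+1},\dots,e_n$. By compactness, one of the
restrictions $D^k\rho(\zeta)|_E$, $1\le k\le m_q$, has norm $\gtrsim1$. So (G3)
gives
\begin{equation}\label{eq:tauq}
\tau_{n-q+1}(\zeta,\ep)\lesssim\ep^{1/m_q}\lesssim\ep^{\kappa}.
\end{equation}

By (G1)--(G3) the metric $|v|_z=|v|_{z,\delta(z)}$ is slowly varying on $\Omega$.
Hence (\cite[Section~1.4]{Hor83}) there are points $\zeta_i$ with the following
properties, where $\delta_i=\delta(\zeta_i)$ and $|\cdot|_i=|\cdot|_{\zeta_i}$.
The sets $W_i=\{|z-\zeta_i|_i<c\}$ cover $\Omega$. The sets
$W_i^*=\{|z-\zeta_i|_i<2c\}$ lie in $\Omega$, have bounded overlap, and
$\delta\simeq\delta_i$ on $W_i^*$. There is a partition of unity
$\chi_i\in C_c^\infty(W_i)$ whose derivatives of each order are bounded, uniformly
in $i$, for the norm $|\cdot|_i$. We also fix radial mollifiers $\varphi_i$, of
integral $1$ and radius $c'\delta_i$, such that
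$W_i+\operatorname{supp}\varphi_i\subset W_i^*$. No constant below depends on the
indices of this covering. Comparing volumes by (G1) and (G2), we get
\begin{equation}\label{eq:count}
\#\{i:\ \delta_i\ge\eta,\ d(z,\zeta_i)\le\ep\}\lesssim(\ep/\eta)^{2n}.
\end{equation}
The slices of $W_i^*$ in the direction $e_1$ are disks of radius
$\lesssim\delta_i$. The embedding $L^2_\kappa(\C)\subset L^{2/(1-\kappa)}(\C)$ and
H\"older's inequality therefore give
\begin{equation}\label{eq:thin}
\|u\|_{W_i^*}\lesssim\delta_i^{\kappa}\|u\|_{L^2_\kappa}.
\end{equation}

\begin{lem}\label{lem:h}
There are smooth functions $h_i\simeq d(\cdot,\zeta_i)$ on $\overline\Omega$ such
that
\[
0\le\cL(\log h_i)(v)\lesssim|v|^2,\qquad |\nabla^kh_i|\lesssim h_i^{1-k},\qquad
|Dh_i(z)v|\lesssim h_i(z)\,|v|_{z,h_i(z)} .
\]
\end{lem}

\begin{proof}
If $\zeta_i$ is not near $\partial\Omega$, take $h_i=1$. Otherwise let $\chi$ be a
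cut-off function supported in $B(\zeta_i,R_0)$ and equal to $1$ on
$B(\zeta_i,R_0/2)$. Put $\log h_i=\chi\log|F_{\zeta_i}|+C|z|^2$. On
$\overline\Omega$, the first term is pluriharmonic in the smaller ball. Outside
this ball $d(\cdot,\zeta_i)\simeq1$, so that its derivatives are bounded. With
(G4) and $C$ large, this gives everything except the last inequality. That one is
trivial unless $\ep=h_i(z)$ is small. In that case it follows from (G2) and
Cauchy's inequalities for $F_{\zeta_i}$ on $P_{C\ep}(\zeta_i)$.
\end{proof}

We denote by $|\cdot|_*$ the norm on $1$-forms dual to $|\cdot|_z$.

\begin{lem}\label{lem:L2}
\leavevmode
\begin{enumerate}
\item Let $\phi$ be smooth and plurisubharmonic on $\overline\Omega$. Let
$g=\alpha\wedge g_1+g_2$ be a $\db$-closed $L^2$ form of positive degree, where
$\alpha$ is a $(0,1)$-form and $g_2=0$ unless $g$ has degree $q$. Then $g=\db u$
with
\[
\int_\Omega|u|^2e^{-\phi}\lesssim
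\int_\Omega\big(|\alpha|_*^2|g_1|^2+\delta^{2\kappa}|g_2|^2\big)e^{-\phi},
\]
and the constant does not depend on $\phi$.
\item For $u\in\cD$ of degree $q$,
$\|u\|_{L^2_\kappa}\lesssim\|\db u\|+\|\vartheta u\|$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\psi_i=(1+|z-\zeta_i|_i^2)(\delta_i/h_i)^{2n+6}e^{C|z|^2}$. For $C$ large,
\begin{equation}\label{eq:logpsh}
\cL(\log\psi_i)(v)\ge|v|_i^2\,(1+|z-\zeta_i|_i^2)^{-2}.
\end{equation}
By (G1) and (G2), $|z-\zeta_i|_i\lesssim h_i/\delta_i$ and
$|v|_i\lesssim(h_i/\delta_i)|v|_z$. Thus
$\psi_i+|D\psi_i|_*\lesssim(\delta_i/h_i)^{2n+3}$, and \eqref{eq:count} gives
\begin{equation}\label{eq:sumpsi}
\sum_{\delta_i\simeq\eta}\big(\psi_i+|D\psi_i|_*\big)\lesssim
\Big(\frac{\eta}{\eta+\delta}\Big)^3 .
\end{equation}

(1) The series $\Psi=\sum\psi_i/\delta_i$ converges in $C^\infty(\Omega)$. By
\eqref{eq:sumpsi}, $\Psi\simeq1/\delta$ and $|D\log\Psi|_*\lesssim1$. Next,
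$\cL(\log\Psi)\ge\sum\frac{\psi_i}{\delta_i\Psi}\cL(\log\psi_i)$. Keeping one term
with $z\in W_i$, we get $\cL(\log\Psi)(v)\gtrsim|v|_z^2$. So a small multiple
$\psi$ of $\log\Psi$ satisfies $\cL\psi(v)\gtrsim|v|_z^2$ and
$|\partial\psi(v)|^2\le\cL\psi(v)$.

Let $A=\sum\psi_{z_\nu\bar z_{\nu'}}\,d\bar z_{\nu'}\wedge\iota_\nu$ and
$[g]^2=\langle A^{-1}g,g\rangle$. The Cauchy--Schwarz inequality gives
$[\db\psi\wedge u]\le|u|$ and $[\alpha\wedge g_1]\lesssim|\alpha|_*|g_1|$. In
degree $q$ the eigenvalues of $A$ are sums of $q$ eigenvalues of $\cL\psi$, so
$[g_2]\lesssim\delta^\kappa|g_2|$ by \eqref{eq:tauq}.

We conclude by the argument of Berndtsson and Charpentier \cite{BC00}. On a
pseudoconvex $\Omega'\Subset\Omega$, let $u$ be the minimal solution of $\db u=g$
for the weight $\phi+\psi/4$. Then $ue^{\psi/4}$ is orthogonal to $\ker\db$ for the
weight $\phi+\psi/2$. H\"ormander's estimate, in the form
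\cite[Th\'eor\`eme~4.1]{Dem82}, yields
\[
\int_{\Omega'}|u|^2e^{-\phi}\le
2\int_{\Omega'}\big[g+\tfrac14\db\psi\wedge u\big]^2e^{-\phi}\le
4\int_{\Omega}[g]^2e^{-\phi}+\frac14\int_{\Omega'}|u|^2e^{-\phi}.
\]
We absorb the last term and take a weak limit as $\Omega'$ exhausts $\Omega$.

(2) The functions $\sum_{\delta_i\simeq\eta}\psi_i$ are smooth and
plurisubharmonic on $\overline\Omega$, and bounded uniformly in $\eta$. If
$\delta(z)\le\eta$, one of the indices satisfies $|z-\zeta_i|_i\lesssim1$. By
\eqref{eq:logpsh} and \eqref{eq:tauq}, every sum of $q$ eigenvalues of the complex
Hessian at $z$ is then $\gtrsim\eta^{-2\kappa}$. This is Catlin's criterion
\cite[Theorem~2.2]{Cat87} for a subelliptic estimate of order $\kappa$.
\end{proof}

A subelliptic estimate thus holds in every positive degree. We use its standard
consequences (\cite{KN65}, \cite[Section~1]{Koh79}, \cite{Str10}): the operators
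$\Pi$, $K$, $K^*$ are continuous on $C^\infty(\overline\Omega)$, $\Pi$ is bounded
on $L^2_s$ for $s\ge0$, and $K$, $K^*$ are bounded from $L^2$ to $L^2_\kappa$.

Constant vector fields commute with $\db$ but do not respect the boundary
condition. We now modify them. Let $\omega=\sum\omega_\nu d\bar z_\nu$ be smooth on
$\overline\Omega$, with $\omega_\nu=\rho_{\bar z_\nu}/\sum|\rho_{z_{\nu'}}|^2$ near
$\partial\Omega$. Let $Z=\sum\omega_\nu\partial_{z_\nu}$, so that $Z\rho=1$ near
$\partial\Omega$. For a constant complex vector field $X$ put
\[
\widetilde Xu=Xu+\vartheta\big((X\rho)\,\omega\wedge u\big)
+(X\rho)\,\omega\wedge\vartheta u .
\]
Expanding $\vartheta$, we find
\begin{equation}\label{eq:tilde}
\widetilde Xu=Xu-(X\rho)Zu-\sum_\nu\iota_\nu
\big(\partial_{z_\nu}((X\rho)\omega)\wedge u\big).
\end{equation}

\begin{lem}\label{lem:tilde}
The operator $\widetilde X$ commutes with $\vartheta$ and preserves $\cD$ and
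$\cD\cap\ker\Pi$. If $X$ has type $(1,0)$, then
$\widetilde Xu=\vartheta(\ell\wedge u)+\ell\wedge\vartheta u$ for a $(0,1)$-form
$\ell$ with $|\ell|\lesssim|X|$ and $\ell\wedge\cD\subset\cD$.
\end{lem}

\begin{proof}
The commutation follows from $\vartheta^2=0$. Hence the formal adjoint
$\widetilde X^*$ commutes with $\db$. By \eqref{eq:tilde}, the principal part of
$\widetilde X$ is a tangential vector field, so integration by parts produces no
boundary term. For $u\in\cD$ and $g$ smooth on $\overline\Omega$ we get
\[
(\widetilde Xu,\db g)=(u,\db\widetilde X^*g)=(\widetilde X\vartheta u,g),
\]
so $\widetilde Xu\in\cD$. If $\Pi u=0$ and $\db g=0$, then
$(\widetilde Xu,g)=(u,\widetilde X^*g)=0$, and such $g$ are dense in $\ker\db$.
Finally, for $X=\sum c_\nu\partial_{z_\nu}$ take
$\ell=(X\rho)\omega-\sum c_\nu d\bar z_\nu$. It satisfies
$\sum\rho_{z_\nu}\ell_\nu=0$ on $\partial\Omega$.
\end{proof}

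\subsection{Weighted estimates of the Euclidean derivatives}

Fix $j$, let $h=h_j$, and put
\[
\|u\|_{k,s}=\sum_{b\le k}\|h^{s+b}\nabla^bu\| .
\]

\begin{prop}\label{prop:apriori}
Let $u\in\cD$, and let $v$ be a form of the same degree, smooth on
$\overline\Omega$. Assume that $\db v=0$ unless the degree is $q-1$, and that
$\Pi u=0$ unless the degree is $q$. Then, for $k\ge1$ and $s\ge0$,
\[
\|u\|_{k,s}\lesssim\cR+\|\delta^su\|,\qquad
\cR=\|u-v\|_{k,s}+\|\db v\|_{k,s+\kappa}+\|\vartheta u\|_{k,s+\kappa}.
\]
\end{prop}

\begin{proof}
Let $w=h^{k+s}$, $I=\|u\|_{k,s}+\cR$ and $J=\|u\|_{k-1,s}+\cR$. We first prove
that $I\lesssim J$. Since $\db u=\db v+\db(u-v)$ and $h\lesssim1$,
\begin{equation}\label{eq:Du}
\|\db u\|_{k-1,s+1}+\|\vartheta u\|_{k-1,s+1}\lesssim\cR .
\end{equation}

Let $Y$ be a smooth vector field which is either of type $(0,1)$, or of type
$(1,0)$ with $Y\rho=0$ on $\partial\Omega$. For $f\in\cD$ one has
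(\cite{BS91}, \cite[Lemma~5.6]{Str10})
\[
\|Yf\|^2_{L^2_{k-1}}\lesssim\|\db f\|^2_{L^2_{k-1}}+\|\vartheta f\|^2_{L^2_{k-1}}
+\|f\|_{L^2_{k-1}}\|f\|_{L^2_k};
\]
in degree $0$ this is only an integration by parts. Take $f=wu$. By \eqref{eq:Du}
and $|\nabla^bw|\lesssim wh^{-b}$, we get
$\|w\nabla^{k-1}Yu\|\lesssim(IJ)^{1/2}$.

Modulo such fields $Y$ and operators of order zero, every vector field is a
multiple of $Z$. Moreover \eqref{eq:tilde} shows that $Z$ is congruent to
$-\sum\overline{\omega_\nu}\,\widetilde\partial_{\bar z_\nu}$. For
$\alpha=(\nu_1,\dots,\nu_k)$ put $\omega_\alpha=\omega_{\nu_1}\cdots\omega_{\nu_k}$
and
\begin{gather*}
U_\alpha=\widetilde\partial_{\bar z_{\nu_1}}\cdots
\widetilde\partial_{\bar z_{\nu_k}}u,\qquad
V_\alpha=\partial_{z_{\nu_1}}\cdots\partial_{z_{\nu_k}}v,\\
U=(-1)^k\sum\overline{\omega_\alpha}\,U_\alpha,\qquad
V=\sum\omega_\alpha V_\alpha .
\end{gather*}
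Then $I\lesssim\|wZ^ku\|+(IJ)^{1/2}$, and both $\|w(U-Z^ku)\|$ and
$\|w(V-Z^ku)\|$ are $\lesssim(IJ)^{1/2}$. Therefore
\begin{equation}\label{eq:I2}
I^2\lesssim|(wU,wV)|+I^{3/2}J^{1/2}.
\end{equation}

The product $(wU,wV)$ is a sum of terms $(U_\alpha,\varphi V_\beta)$, where
$\varphi$ is $w^2$ times a fixed smooth function. By Lemma~\ref{lem:h} and (G1),
\[
|\db\varphi|_*\lesssim w^2(\delta/h)^{1/m}.
\]
The function $\phi=2\log w$ is plurisubharmonic. So Lemma~\ref{lem:L2}(1) solves
\[
\db g=\db(\varphi V_\beta)=\db\varphi\wedge V_\beta+\varphi\,\db V_\beta
\]
with $\|g/w\|\lesssim\mathcal E+\cR$, where
$\mathcal E=\|(\delta/h)^{1/m}w\nabla^ku\|$. Hence
$|(U_\alpha,g)|\lesssim I(\mathcal E+\cR)$.

The form $G=\varphi V_\beta-g$ is $\db$-closed, and $\|G/w\|\lesssim I$. If
$\Pi u=0$, then $(U_\alpha,G)=0$ by Lemma~\ref{lem:tilde}. Otherwise the degree is
$q$. Since $\delta\lesssim h$, Lemma~\ref{lem:L2}(1) gives $G=\db g'$ with
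$\|g'/(wh^\kappa)\|\lesssim I$. By Lemma~\ref{lem:tilde},
\[
|(U_\alpha,G)|=|(\vartheta U_\alpha,g')|\lesssim
\|\vartheta u\|_{k,s+\kappa}\,I .
\]
In both cases $|(wU,wV)|\lesssim I(\mathcal E+\cR)$.

Splitting $\Omega$ along $\{\delta=\eta h\}$, we have
$\mathcal E\lesssim\eta^{1/m}I+\eta^{-k}\|h^s\delta^k\nabla^ku\|$. On a Euclidean
ball $B(z,c\delta(z))$ the function $h$ is comparable to a constant. The interior
estimates for the elliptic operator $\db+\vartheta$ on these balls and
\eqref{eq:Du} give $\|h^s\delta^k\nabla^ku\|\lesssim J$. For $\eta$ small,
\eqref{eq:I2} now yields $I\lesssim J$.

By induction on $k$, $\|u\|_{k,s}\lesssim\cR+\|h^su\|$. Consider the inner normal at
a boundary point where $h=h_0$. On it, $h\simeq h_0$ for $\delta<ch_0$, and
$\delta<\eta h$ implies $\delta<2\eta h_0$ when $\eta$ is small. The
one-dimensional Sobolev inequality on $[0,ch_0]$ gives
\[
\|h^su\|\le C\eta^{1/2}\|u\|_{1,s}+\eta^{-s}\|\delta^su\|,
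\]
and the first term can be absorbed.
\end{proof}

\begin{lem}\label{lem:bump}
Let $g\in C_c^\infty(W_j^*)$ and $k\ge1$. Then
$\|Sg\|_{k,0}\lesssim\delta_j^\gamma\|g\|_{k,0}$.
\end{lem}

\begin{proof}
By \eqref{eq:thin} and duality,
$\|Kg\|$ and $\|K^*g\|$ are $\lesssim\delta_j^\kappa\|g\|$. We claim that also
\begin{equation}\label{eq:Pweight}
\|\delta^\kappa\Pi g\|\lesssim\delta_j^\kappa\|g\| .
\end{equation}
For $f\in L^2$ with compact support let $Mf=\sum\varphi_i*(\chi_if)$. Then
$\|Mf\|\lesssim\|f\|$ and $\|Mf\|_{L^2_1}\lesssim\|f/\delta\|$. By interpolation,
$\|Mf\|_{L^2_\kappa}\lesssim\|\delta^{-\kappa}f\|$. Since $\db\Pi g=0$ and
$\vartheta\Pi g=\vartheta g$, the form $\Pi g$ is harmonic outside the support of
$g$. If $f$ vanishes on $\{C^{-1}\delta_j\le\delta\le C\delta_j\}$, with $C$ large,
the mean value property and \eqref{eq:thin} give
\[
|(\Pi g,f)|=|(\Pi g,Mf)|=|(g,\Pi Mf)|\lesssim
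\delta_j^\kappa\|g\|\,\|\delta^{-\kappa}f\| .
\]
On the remaining set the estimate is trivial, so \eqref{eq:Pweight} holds.

Apply Proposition~\ref{prop:apriori} to $u=g-\Pi g$ and $v=-\Pi g$. As
$h\simeq\delta_j$ on $W_j^*$, we obtain
$\|\Pi g\|_{k,s}\lesssim\delta_j^s\|g\|_{k,0}$ for $s=0$ and $s=\kappa$. Then apply
it with $s=0$ to $u=v=Kg$ and to $u=v=K^*g$. By \eqref{eq:hodge} its hypotheses
hold, and $\cR\le\|g\|_{k,\kappa}+\|\Pi g\|_{k,\kappa}$.
\end{proof}

\subsection{An anisotropic Caccioppoli inequality}

We keep $h=h_j$ and assume that $\zeta_j$ is near $\partial\Omega$. Let $(z_\nu)$ be
the coordinates centered at $\zeta_j$ given by an orthonormal basis $(e_\nu)$ in
which $e_1$ is the unit normal. Let $B$ be a Euclidean ball of radius $r$ such that
$2B$ lies in a small fixed ball around $\zeta_j$ and $h\lesssim r$ on
$2B\cap\Omega$. Let $s_1,\dots,s_n$ satisfy
\[
0<s_\nu\le r,\qquad|s_\nu e_\nu|_j\lesssim1 .
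\]
We write $X^\mu$ for the monomials in the $2n$ fields $s_\nu\partial_{z_\nu}$,
$s_\nu\partial_{\bar z_\nu}$, and we put
\[
\cN_k(u,B)=\sum_{b+|\mu|\le k}\|h^b\nabla^bX^\mu u\|_B .
\]

\begin{prop}\label{prop:cacc}
For $u\in\cD$,
\[
\cN_k(u,B)\lesssim\sum_{b\le k}\|h^b\nabla^bu\|_{2B}
+r\,\cN_k(\db u,2B)+r\,\cN_k(\vartheta u,2B).
\]
\end{prop}

\begin{proof}
Let $k\ge1$, and let $\cR$ be the sum of the last two terms. Choose
$\chi\in C_c^\infty(2B)$ with $0\le\chi\le1$, $\chi=1$ on $B$ and
$|\nabla\chi|\lesssim1/r$. Put
\[
I=\sum_{b+|\mu|\le k}\|\chi^{b+|\mu|}h^b\nabla^bX^\mu u\| .
\]
Let $I'$ be the part of this sum with $|\mu|<k$, and $I_0$ the part with $\mu=0$.
It is enough to prove that, for $0<\eta<1$,
\begin{equation}\label{eq:two}
I\lesssim I'+\cR\qquad\text{and}\qquad I'\lesssim\eta I+\eta^{1-k}I_0 .
\end{equation}

Say that a function $c$ has weight $b$ if $|\nabla^aX^\mu c|\lesssim h^{b-a}$ for
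all $a$ and $\mu$. Weights add under products, and $\nabla$ lowers the weight by
one. Fixed smooth functions have weight $0$. By (G1) and (G2),
$|s_\nu e_\nu|_{z,h(z)}\lesssim1$ for all $z\in\Omega$. Hence, for each of our
fields $X$, the function $X\rho$ has weight $1$ by (G3), and $|Xh|\lesssim h$ by
Lemma~\ref{lem:h}. Let $\widetilde X^\mu$ be the product of the modified fields. By
\eqref{eq:tilde},
\begin{equation}\label{eq:lower}
\widetilde X^\mu-X^\mu=\sum c\,\nabla^bX^{\mu'},\qquad
b+|\mu'|\le|\mu|,\quad|\mu'|<|\mu|,
\end{equation}
with matrices $c$ of weight $b$.

Let $|\mu|=k$ and write $X^\mu=XX^{\mu'}$. Put $V'=X^{\mu'}u$, $V=XV'$,
$U'=\widetilde X^{\mu'}u$ and $U=\widetilde XU'$. By Lemma~\ref{lem:tilde}, $U$ and
$U'$ are in $\cD$. By \eqref{eq:lower},
\[
\|\chi^k(U-V)\|+\|\chi^{k-1}U'\|+\|\chi^{k-1}V'\|\lesssim I' .
\]
Since $X$ commutes with $\db$ and $\widetilde X$ with $\vartheta$, the norms on $2B$
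of $\db V$, $\db V'$, $\vartheta U$ and $\vartheta U'$ are $\lesssim\cR/r$. If
$X=s_\nu\partial_{\bar z_\nu}$, then $X=s_\nu(\db\iota_\nu+\iota_\nu\db)$, and
\[
(\chi^{2k}U,V)=s_\nu\big(\vartheta(\chi^{2k}U),\iota_\nu V'\big)
+s_\nu\big(\chi^{2k}U,\iota_\nu\db V'\big).
\]
If $X=s_\nu\partial_{z_\nu}$, then Lemma~\ref{lem:tilde} gives
\[
(U,\chi^{2k}V)=\big(\ell\wedge U',\db(\chi^{2k}V)\big)
+\big(\ell\wedge\vartheta U',\chi^{2k}V\big).
\]
As $s_\nu+|\ell|\lesssim r$, both expressions are $O(I(I'+\cR))$. Thus
$\|\chi^kV\|^2\lesssim I(I'+\cR)$, which proves the first inequality in
\eqref{eq:two}.

For the second one, take real coordinates $y_1,\dots,y_{2n}$ obtained by replacing
$\operatorname{Re}z_1$ with $y_1=\rho$. Let $Y_a=s'_a\partial_{y_a}$, where $s'_a$
is the corresponding $s_\nu$. Note that $s_1\lesssim\delta_j\lesssim h$. Each $Y_a$
differs from the corresponding real constant field by a vector field with
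coefficients of weight $1$. Arguing as for \eqref{eq:lower}, we may therefore replace
$X$ by $Y$ in $I$ and in $I'$.

For $y$ with $\chi(y)>0$, consider the box centered at $y$ with sides
$c\chi(y)\max\{h(y),s'_a\}$, intersected with $\{y_1<0\}$. We have $h\lesssim r$,
$|\nabla h|\lesssim1$ and $|Y_ah|\lesssim h$. So, for $c$ small, $\chi$ and $h$ are
comparable to constants on this box. Hence a family of such boxes with bounded
overlap covers $\Omega\cap\{\chi>0\}$. Divide each of them into boxes $Q$ with sides
$l_a\simeq\chi\max\{h,\eta s'_a\}$. On a cube, the $L^2_k$ norm is controlled by the
$L^2$ norms of the function and of its pure derivatives of order $k$
(\cite{Smi61}). After scaling, this reads
\[
\|l^\alpha\partial_y^\alpha u\|_Q\lesssim\|u\|_Q
+\sum_a\|l_a^k\partial_{y_a}^ku\|_Q,\qquad|\alpha|\le k .
\]
Summing the squares, we get
$\eta^{|\mu|}\|\chi^{b+|\mu|}h^b\nabla^bY^\mu u\|\lesssim I_0+\eta^kI$ whenever
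$b+|\mu|\le k$. For $|\mu|<k$ this is the required inequality.
\end{proof}

\subsection{$L^p$ estimates between two polydisks}

Let $\Gamma$ be the convolution with the fundamental solution of
$\Box=\db\vartheta+\vartheta\db=-\frac14\Delta$ in $\C^n$. For $S=\Pi$, $K$, $K^*$
let $S^0=\db\vartheta\Gamma$, $\vartheta\Gamma$, $\db\Gamma$ respectively, forms
being extended by zero. Put $H=S-S^0$ on $\Omega$. By \eqref{eq:hodge},
$\Box Hf=0$, and $H^*$ is the operator associated in the same way with $S^*$. So $H$
has a matrix kernel $H(z,\zeta)$ which is harmonic in each variable. By the mean
value property and the continuity of $S$ and $S^*$ on $C^\infty(\overline\Omega)$,
this kernel is smooth on $\Omega\times\overline\Omega$ and on
$\overline\Omega\times\Omega$.

For two indices $i,j$ put
\[
\ep=\ep_{ij}=d(\zeta_i,\zeta_j),\qquad t=t_{ij}=\min\{\delta_i,\delta_j\}/\ep\le1 .
\]
For real derivatives $\partial^\alpha$, $\partial^\beta$ of the same order $l\ge1$,
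let $T=T_{ij}$ be the operator with kernel
\[
T(z,\zeta)=\ep^{-\gamma}\,\delta_i^l\delta_j^l\;\chi_i(z)\,
\partial_z^\alpha\partial_\zeta^\beta H(z,\zeta)\,\chi_j(\zeta).
\]

\begin{prop}\label{prop:block}
Let $L>0$. Let $1<p<\infty$, the value $p=\infty$ being allowed if $\gamma=\kappa$.
If $l$ is large enough, then $\|T_{ij}\|_{L^p\to L^p}\lesssim t_{ij}^L$.
\end{prop}

\begin{proof}
The adjoint of $T$ is an operator of the same kind, so we may assume $p\ge2$. The
constants below may depend on $l$.

\emph{Step 1: the $L^2$ estimate.} By the mean value property,
\begin{equation}\label{eq:T}
Tf=\ep^{-\gamma}\chi_i\,\delta_i^l\partial^\alpha Hg
=\ep^{-\gamma}\chi_i\cdot\big((\delta_i^l\partial^\alpha\varphi_i)*Hg\big),
\qquad g=(-\delta_j)^l\partial^\beta\varphi_j*(\chi_jf).
\end{equation}
Here $g\in C_c^\infty(W_j^*)$, and $\|g\|_{k,0}\lesssim\|f\|$ for every $k$. Fix a
large ball $\mathbb B\supset\overline\Omega$. We have
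\begin{equation}\label{eq:Sg}
\|Sg\|_{k,0}+\delta_j^k\|\nabla^kS^0g\|_{L^2(\mathbb B)}
\lesssim\delta_j^\gamma\|f\|,\qquad k\ge0 .
\end{equation}
For $S$ this is Lemma~\ref{lem:bump}. The operator $S^0$ commutes with derivatives.
It is bounded on $L^2$ if $\gamma=0$; otherwise it has order $-1$, and we use
\eqref{eq:thin} and duality.

On $W_i$ we have $h=h_j\simeq\ep$, so
$\|\nabla^lSg\|_{W_i}\lesssim\ep^{\gamma-l}\|f\|$. The same bound holds for $S^0g$.
This is clear if $\ep\le C\delta_j$. If not, then
$\operatorname{dist}(W_i,W_j^*)\gtrsim\ep$ because $h$ is Lipschitz, and we use that
$S^0g$ is harmonic outside $W_j^*$. Hence $\|T\|\lesssim(\delta_i/\ep)^l$. The same
argument applies to $T^*$. Using also \eqref{eq:T}, we obtain
\begin{equation}\label{eq:T2}
\|T\|\lesssim t^l,\qquad\|\nabla^kT\|\lesssim\delta_i^{-k}.
\end{equation}

We shall use the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
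\|u\|_{L^\infty}\lesssim\|u\|_{L^2}^{7/8}\|\nabla^{8n}u\|_{L^2}^{1/8},\qquad
u\in C_c^\infty(\C^n).
\end{equation}
If $\ep$ is bounded below, then $\delta_i\gtrsim t$, and we get
$\|Tf\|_{L^\infty}\lesssim t^{7l/8-n}\|f\|$, which is enough. So we assume from now
on that $\ep$ is small.

\emph{Step 2: Euclidean truncations.} We work in the coordinates centered at
$\zeta_j$ given by a $(\zeta_j,\ep)$-extremal basis. Choose powers of two
$a_1\le\dots\le a_n$, with $a_1\ge\ep$ and $a_\nu\simeq\tau_\nu(\zeta_j,\ep)$, such
that the polydisk $R=\{|z_\nu|<a_\nu\}$ contains $W_i^*$ and $W_j^*$. By (G1) and
(G2),
\begin{equation}\label{eq:ta}
|ta_\nu e_\nu|_i+|ta_\nu e_\nu|_j\lesssim1 .
\end{equation}
For dyadic $r$ let $\sigma_\nu=\min\{r,a_\nu\}$ and $V_r=\prod\sigma_\nu^2$. Let
$\partial_r^\mu$ denote the monomials in $\sigma_\nu\partial_{z_\nu}$,
$\sigma_\nu\partial_{\bar z_\nu}$. Fix a real even function
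$\theta\in C_c^\infty(\C^n)$ equal to $1$ for $|z|\le11n$. Let $T_r$ have kernel
$(1-\theta((z-\zeta)/r))T(z,\zeta)$; thus $T_{a_n}=0$. Multiplying a kernel by
$\theta_1((z-\zeta)/r)$, with $\theta_1\in C_c^\infty$, increases the $L^2$ operator
norm at most by a factor $C\|\widehat{\theta_1}\|_{L^1}$. This follows from Fourier
inversion, and we use it freely. We claim that
\begin{equation}\label{eq:Tr}
\|\partial_r^\mu T_r\|\lesssim t^{-|\mu|}A_r,\qquad
A_r=1+r\ep^{-\gamma},\qquad a_1\le r\le a_n .
\end{equation}

Let $k=|\mu|$. Define on $\mathbb B$
\[
Ef=\ep^{-\gamma}\Big(|S^0g|+\one_\Omega\sum_{b\le k}h^b
\big(|\nabla^bSg|+r|\nabla^b\Pi g|\big)\Big).
\]
The map $E$ is sublinear, and $\|Ef\|_{L^2(\mathbb B)}\lesssim A_r\|f\|$ by
\eqref{eq:Sg}.

Let $B$ be a ball of radius $r$ which meets $W_i$. Suppose first that $f=0$ on
$10B$, so that $g=0$ on $9B$. We have $h\lesssim\ep+r\lesssim r$ on $8B\cap\Omega$.
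By \eqref{eq:ta}, Proposition~\ref{prop:cacc} applies to the balls $4B$ and $2B$ with
$s_\nu=t\sigma_\nu$. Apply it on $4B$ to $g-\Pi g$, which lies in $\cD$ and is
annihilated by $\db$ and $\vartheta$ on $9B\cap\Omega$. This gives
\[
\cN_k(\Pi g,4B)\lesssim\sum_{b\le k}\|h^b\nabla^b\Pi g\|_{8B}.
\]
If $S=K$ or $K^*$, apply it next on $2B$ to $Sg\in\cD$. By \eqref{eq:hodge}, one of
the forms $\db Sg$, $\vartheta Sg$ is zero, and the other equals $\pm\Pi g$ on
$9B\cap\Omega$. Lastly, $S^0g$ is harmonic on $9B$. In all cases we get
\[
\|X^{\mu'}Hg\|_{2B}\lesssim\ep^\gamma\|Ef\|_{L^2(8B)},\qquad|\mu'|\le k .
\]
By \eqref{eq:ta} the functions $X^{\mu'}\chi_i$ are bounded. So \eqref{eq:T} yields
$\|\partial_r^\mu Tf\|_B\lesssim t^{-k}\|Ef\|_{L^2(8B)}$. For an arbitrary $f$,
sublinearity then gives
\[
\|\partial_r^\mu T(\one_{(10B)^c}f)\|_B\lesssim
t^{-k}\big(\|Ef\|_{L^2(8B)}+A_r\|f\|_{10B}\big).
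\]

Partition $\C^n$ into cubes $Q$ of diameter $r$, and let $B_Q$ be the concentric
balls of radius $r$. Summing the squares of the last inequality, we see that
$\sum_Q\one_Q\,\partial_r^\mu T\,\one_{(10B_Q)^c}$ has norm $\lesssim t^{-k}A_r$. Its
kernel agrees with that of $\partial_r^\mu T$ for $|z-\zeta|\ge11r$. Leibniz's rule
now gives \eqref{eq:Tr}.

Write $T=\Delta_*+\sum_{a_1\le r<a_n}\Delta_r$, where $\Delta_*=T-T_{a_1}$ and
$\Delta_r=T_r-T_{2r}$. Each piece has $L^2$ norm $\lesssim t^l$ by \eqref{eq:T2}. The
value $\Delta_rf(z)$ depends only on $f$ on $R\cap B(z,Cr)$, a set of volume
$\lesssim V_r$. So \eqref{eq:GN} in the variables $z_\nu/\sigma_\nu$, together with
\eqref{eq:Tr}, gives
\begin{equation}\label{eq:Dinf}
\|\Delta_r\|_{L^\infty\to L^\infty}\lesssim t^{-n}A_r^{1/8}\|\Delta_r\|^{7/8}.
\end{equation}
In the same way, \eqref{eq:T2} and $a_1\lesssim\delta_i/t$ show that $\Delta_*$ has
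norm $\lesssim t^{7l/8-n}$ on $L^\infty$, hence on every $L^p$ with $p\ge2$.

\emph{Step 3: the operators $K$ and $K^*$.} Let $\lambda=\min\{a_n,\ep^\kappa\}$ and
$\xi_r=\min\{r/\lambda,\lambda/r\}^{1/2}$. We claim that
\begin{equation}\label{eq:gain}
\|\Delta_r\|\lesssim\xi_r/t,\qquad a_1\le r<a_n .
\end{equation}
The proof uses the coordinates only through \eqref{eq:ta}, which is symmetric in $i$
and $j$. Passing to adjoints, we may thus assume $S=K^*$. The kernel of $\Delta_r$ is
supported in $11r\le|z-\zeta|\le Cr$. So it is enough to bound
$\|\one_BT\one_{(10B)^c}\|$ for balls $B$ of radius $r$. Let $u=K^*g$.

Suppose $r\le\lambda$. The Morrey--Kohn inequality gives
$\|\partial_{\bar z_n}u\|\le\|\db u\|+\|\vartheta u\|\le\|g\|$, and also
$\|\nabla S^0g\|\lesssim\|g\|$. By \eqref{eq:T}, \eqref{eq:Sg} and \eqref{eq:ta},
\[
\|\partial_{\bar z_n}Tf\|\lesssim\big(\ep^{-\kappa}+(ta_n)^{-1}\big)\|f\|
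\lesssim(t\lambda)^{-1}\|f\| .
\]
Since $Tf$ has compact support, the same bound holds for $\partial_{x_n}Tf$, where
$x_n=\operatorname{Re}z_n$. Hence
\[
\|Tf\|_B^2\lesssim r\,\|Tf\|\,\|\partial_{x_n}Tf\|\lesssim
\frac{r}{t\lambda}\|f\|^2 .
\]

Suppose $r>\lambda$. Then $\lambda=\ep^\kappa$. Let $f=0$ on $10B$, and let
$\chi\in C_c^\infty(4B)$ be a cut-off function with $\chi=1$ on $2B$ and
$|\nabla\chi|\lesssim1/r$. On $9B\cap\Omega$ we have $\db u=0$ and
$\db\vartheta u=0$. Therefore
\[
\|\chi\vartheta u\|^2=\big(u,\db(\chi^2\vartheta u)\big)\lesssim
r^{-1}\|u\|\,\|\chi\vartheta u\| .
\]
Lemma~\ref{lem:L2}(2) now gives
$\|\chi u\|_{L^2_\kappa}\lesssim\|u\|/r\lesssim\ep^\kappa\|f\|/r$. The harmonic form
$S^0g$ satisfies the same estimate. By \eqref{eq:T} and \eqref{eq:thin},
\[
\|Tf\|_B\lesssim\ep^{-\kappa}\delta_i^\kappa\|\chi Hg\|_{L^2_\kappa}
\lesssim\frac{\lambda}{r}\|f\| .
\]
This proves \eqref{eq:gain}.

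We have $A_r\lesssim\xi_r^{-2}$ and
$\|\Delta_r\|^{7/8}\lesssim(t^l)^{3/8}(\xi_r/t)^{1/2}$. So \eqref{eq:Dinf} gives
\[
\|\Delta_r\|_{L^\infty\to L^\infty}\lesssim t^{3l/8-n-1}\,\xi_r^{1/4}.
\]
The sum of $\xi_r^{1/4}$ over dyadic $r$ is bounded by an absolute constant. This
proves the proposition for $p=\infty$, and for $p\ge2$ by interpolation with
\eqref{eq:T2}.

\emph{Step 4: the projection $\Pi$.} Here $A_r\lesssim1$ and $p<\infty$. Fix
$\nu\in\{1,\dots,n-1\}$ and let
\[
U=T_{a_\nu}-T_{a_{\nu+1}}=\sum_{a_\nu\le r<a_{\nu+1}}\Delta_r .
\]
Write $z=(z',z'')\in\C^\nu\times\C^{n-\nu}$ and $R=R'\times R''$. For
$a_\nu\le r\le a_{\nu+1}$ we have $V_r\simeq|R'|\,r^{2(n-\nu)}$, and a monomial
$\partial_r^\mu$ in the variables $z'$ alone does not depend on $r$. Fix such a
monomial with $|\mu|\le n$, and put $G=\partial_r^\mu U$ and
$G_r=\partial_r^\mu\Delta_r$. Let $M=2n+2$. By \eqref{eq:Tr} and the scaled Sobolev
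inequality,
\[
\|G\|\lesssim t^{-M},\qquad
\|r\nabla_{z''}G_r(z,\cdot)\|_{L^2}\lesssim t^{-M}V_r^{-1/2}.
\]
We regard $G_r$ as a kernel $G_r(z'',\zeta'')$ whose values are operators on
$L^2(R')$. Integrating the square of the last inequality in $z'$, and bounding
operator norms by Hilbert--Schmidt norms, we get
\[
\int\|r\nabla_{z''}G_r(z'',\zeta'')\|^2\,d\zeta''\lesssim t^{-2M}r^{-2(n-\nu)} .
\]
This kernel vanishes for $|z''-\zeta''|>Cr$. Hence
$\int\|\nabla_{z''}G_r\|\,d\zeta''\lesssim t^{-M}/r$, and
\[
\int_{|z''-\zeta''|>2|z''-w''|}\|G(z'',\zeta'')-G(w'',\zeta'')\|\,d\zeta''
\lesssim t^{-M}\sum_{r\gtrsim|z''-w''|}\frac{|z''-w''|}{r}\lesssim t^{-M}.
\]
This is H\"ormander's condition for $G^*$. By the Calder\'on--Zygmund theorem for
Hilbert space valued functions (\cite[Chapter~I]{Ste93}), $G$ has norm
$\lesssim t^{-M}$ on $L^p(\C^{n-\nu};L^2(R'))$ for $2\le p<\infty$.

Give $R'$ its normalized measure. Then the $L^2(R')$ norm of $f$ is at most its
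$L^p(R')$ norm. By Sobolev's inequality, the $L^p(R')$ norm of $Uf$ is controlled by
the $L^2(R')$ norms of the forms $Gf$, $|\mu|\le n$. Thus
$\|U\|_{L^p\to L^p}\lesssim t^{-M}$. Adding the $n-1$ operators $U$ and $\Delta_*$,
we obtain $\|T\|_{L^p\to L^p}\lesssim t^{-M}$ for all $2\le p<\infty$.

The exponent $M$ does not depend on $l$. Interpolating between this bound on $L^{2p}$
and \eqref{eq:T2} gives $\|T\|_{L^p\to L^p}\lesssim t^{l/(p-1)-M}$, which ends the
proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

We need two classical facts on harmonic functions. The second is a form of Bell's
duality \cite{Bel82}.

\begin{lem}\label{lem:harm}
Let $l>k$ and $1<p\le\infty$, and let $p'$ be the conjugate exponent. There is
$\Omega_0\Subset\Omega$ such that, for $u$ harmonic in $\Omega$:
\begin{enumerate}
\item $\|u\|_{L^p_{k+\gamma}}\lesssim
\|\delta^{l-k-\gamma}\nabla^lu\|_{L^p}+\sup_{\Omega_0}|u|$ if $p<\infty$. If
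$p=\infty$ and $\gamma=\kappa$, the same holds with $\Lambda_{k+\kappa}$ on the left.
\item If $u$ is smooth on $\overline\Omega$, then
$|(f,u)|\lesssim\|f\|_{L^p_k}
\big(\|\delta^{k+l}\nabla^lu\|_{L^{p'}}+\sup_{\Omega_0}|u|\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $a\ge0$ and a finite Lebesgue exponent, Hardy's inequality bounds the norm of
$\delta^av$ by that of $\delta^{a+1}\nabla v$ plus an interior term. For $a>0$ this
also holds in $L^\infty$. So (1) reduces to the case $l=k+1$, which is
\cite[Theorems~4.1 and~4.2]{JK95}.

For (2), let $a\ge0$ be an integer, and let $\phi=f/|\nabla\rho|^2$ with $f$
supported near $\partial\Omega$. The field
$\phi(\bar u\nabla\rho^{a+2}-\rho^{a+2}\nabla\bar u)$ vanishes on $\partial\Omega$, so
its divergence has integral zero. This means that
\[
(f,\rho^au)=(D_0f,\rho^{a+1}u)+\sum_b(D_bf,\rho^{a+2}\partial_bu)
\]
for some first order operators $D_b$ with smooth coefficients. The functions
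$\partial_bu$ are harmonic, so we may iterate $k$ times. We get
$|(f,u)|\lesssim\|f\|_{L^p_k}\sum_{b\le k}\|\delta^{k+b}\nabla^bu\|_{L^{p'}}$, and
Hardy's inequality gives (2).
\end{proof}

For $1<p<\infty$, the volume potential $\Gamma$ of a smooth domain maps $L^p_k$ to
$L^p_{k+2}$. So $S^0$ satisfies the conclusions of Proposition~\ref{prop:main}; for
the Lipschitz estimate one uses the Sobolev embedding with $p$ large. It remains to
treat $H$.

Let $p$ be as in Proposition~\ref{prop:block}, and choose $l>k$ so that this
proposition holds with $L=4n+k+2$. For $|\alpha|=|\beta|=l$, let $\mathcal T$ have
kernel
\[
\delta(z)^{l-k-\gamma}\,\partial_z^\alpha\partial_\zeta^\beta H(z,\zeta)\,
\delta(\zeta)^{l+k}.
\]
Up to bounded multiplications on both sides, $\chi_i\mathcal T\chi_j$ is
$(\ep_{ij}/\delta_i)^\gamma(\delta_j/\delta_i)^kT_{ij}$. Its norm on $L^p$ is therefore
$\lesssim t_{ij}^{4n+1}$. If $t_{ij}\ge t$, then $\ep_{ij}\le\delta_j/t$ and
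$\delta_i\ge t\delta_j$. By \eqref{eq:count}, for fixed $j$ this happens for
$O(t^{-4n})$ indices $i$. So the symmetric matrix $(t_{ij}^{4n+1})$ has bounded row
sums. For compactly supported $f$ and $\phi$, Schur's test gives
\begin{equation}\label{eq:schur}
|(\mathcal Tf,\phi)|\lesssim\sum_{i,j}t_{ij}^{4n+1}
\|f\|_{L^p(W_j)}\|\phi\|_{L^{p'}(W_i)}\lesssim\|f\|_{L^p}\|\phi\|_{L^{p'}} .
\end{equation}

Now let $f\in L^2\cap L^p_k$ and $\phi\in C_c^\infty(\Omega)$. Then
$(\delta^{l-k-\gamma}\partial^\alpha Hf,\phi)=(f,u)$, where
\[
u(\zeta)=\int_\Omega\big(\partial_z^\alpha H(z,\zeta)\big)^*\,
\delta(z)^{l-k-\gamma}\phi(z)\,dz .
\]
The form $u$ is harmonic and smooth on $\overline\Omega$, and
$\delta^{k+l}\partial^\beta u=\mathcal T^*\phi$. Since the kernel of $H$ is smooth on
$\overline\Omega\times\Omega$, we have $\sup_{\Omega_0}|u|\lesssim\|\phi\|_{L^1}$. By
Lemma~\ref{lem:harm}(2) and \eqref{eq:schur},
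\[
\|\delta^{l-k-\gamma}\nabla^lHf\|_{L^p}\lesssim\|f\|_{L^p_k}.
\]
Also $\sup_{\Omega_0}|Hf|\lesssim\|f\|_{L^1}$. Lemma~\ref{lem:harm}(1) completes the
proof of Proposition~\ref{prop:main}, and hence of Theorems~\ref{thm:N}
and~\ref{thm:P}. \qed

\section{Proof of Theorem \ref{thm:sharp}}

Assume $a>2/m_q$. We first show that $N_q$ maps $L^2$ to $L^2_{2b}$ for some
$b>1/m_q$. If $N_q$ maps $L^p$ to $L^p_a$, it suffices to interpolate with the
estimate of Theorem~\ref{thm:N} on $L^{p'}$. If $N_q$ maps $L^\infty$ to $\Lambda_a$,
fix $a'\in\left]2/m_q,a\right[$. Then $N_q$ maps $L^\infty$ to $L^{p_1}_{a'}$ for
every finite $p_1>1$. Interpolation with the estimate on $L^{3/2}$ shows that $N_q$
maps $L^2$ to $L^{p_2}_{s}$, where
\[
\frac1{p_2}=\frac12+\frac1{4p_1},\qquad s=\frac{3}{2m_q}+\frac{a'}4>\frac2{m_q}.
\]
For $p_1$ large, the Sobolev embedding gives the claim.

Thus the domain of $\Box_q=N_q^{-1}$ is contained in $L^2_{2b}$. By interpolation,
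the domain of $\Box_q^{1/2}$ is contained in $L^2_b$, which is a subelliptic estimate
of order $b$ in degree $q$. By Catlin's theorem \cite{Cat83}, the order of contact of
$\partial\Omega$ with any $q$-dimensional complex manifold is then at most $1/b$.
Since $1/b<m_q$, this contradicts the definition of $m_q$. \qed

\begin{rem*}
\leavevmode
\begin{enumerate}
\item Lineal convexity was used only through pseudoconvexity and (G1)--(G4).
\item We make no claim on the continuity of $\Pi_q$ on $\Lambda_s$ for
$1\le q\le n-1$. Step~4 above relies on cancellation between the Euclidean scales.
Theorem~\ref{thm:P} and the Sobolev embedding show that $\Pi_q$ maps $\Lambda_s$ to
$\Lambda_{s'}$ for $0<s'<s$.
\end{enumerate}
\end{rem*}

\end{document}
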